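# Smooth equilibria with nested invariant tori on open sets of toroidal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the fixed-boundary problem of magnetohydrostatics on open sets of three-dimensional domains. A linearly stable equilibrium with monotone pressure and constant Diophantine rotational transform persists, with all its invariant tori, under every small smooth change of the boundary, the metric and the pressure profile. Every sufficiently thin tube around an arbitrary closed curve, and every nearby domain, carries such an equilibrium. These domains also carry Beltrami fields whose proportionality factor has nested toroidal level sets. Conversely, if the transform of a stable equilibrium is sheared or non-Diophantine at the boundary, and the pressure gradient does not vanish there, then a generic boundary deformation has no smooth linear response.

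## 1. Introduction

An *equilibrium* on a compact oriented Riemannian solid torus $(\Omega,g)$ is a pair $(B,p)$, smooth up to the boundary, with
$$\operatorname{curl}B\times B=\nabla p,\qquad \operatorname{div}B=0,\qquad B\cdot n|_{\partial\Omega}=0 .$$
These are the equations of magnetohydrostatics, and also the steady Euler equations. When $p$ is constant, $B$ is a Beltrami field.

By Arnold's structure theorem [AK], closed regular pressure levels are invariant tori. Cantarella [C] and Gerner [Ge] obtained Beltrami fields with the same structure in the presence of a Killing field. Grad [Gr] argued that without symmetry, resonances should prevent smooth solutions with nested tori. The underlying boundary value problem is that of Kruskal and Kulsrud [KK]: *given the domain, the pressure profile and the rotational transform, find an equilibrium with nested invariant tori.* This is the problem that stellarator equilibrium codes solve numerically.

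### Previous results

Lortz [Lo] constructed smooth equilibria with closed field lines in mirror-symmetric domains. Without any symmetry, Bruno–Laurence [BL] and Enciso–Luque–Peralta-Salas [ELP] obtained equilibria with piecewise constant pressure and current sheets. Enciso and Peralta-Salas [EP1] constructed Beltrami fields with thin knotted tubes in which invariant tori fill a set of positive measure. Low-shear equilibria have been studied by formal expansions, for example in [SW].

In 2026 the symmetry assertion in Grad's conjecture was disproved. Counterexamples are due to Gómez-Serrano–Liehr–Taylor [GLT] and, in closed form, to Landreman [La]; see also [dLS, I]. Explicit vacuum and force-free examples appear in [V1, V2, FF]. The closest result to ours is that of Enciso, Peñafiel-Tomás and Peralta-Salas [EPP], who construct smooth equilibria of every knot type with any nonzero constant transform.

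In all these counterexamples the domain is an output of the construction. They leave open the possibility that Grad was right for a generic domain. We show that he was not, and we prove that his resonance obstruction does hold for stable equilibria with shear at the boundary.

### Results

For $\iota\in\mathbb R$ and $\ell>0$ let
$$M=\{(z,t)\in\mathbb C\times\mathbb R:|z|\le1\}\big/\big((z,t)\sim(e^{-2\pi i\iota}z,t+\ell)\big),\qquad z=x+iy,\quad \psi=\tfrac12|z|^2 .$$
Let $P\in C^\infty([0,\frac12])$. An equilibrium has **type $(\iota,P)$** if there is an orientation-preserving diffeomorphism $X:M\to\Omega$ with
$$X^*(B\lrcorner\,\mathrm{vol})=dx\wedge dy,\qquad p\circ X=P(\psi).$$
Then $B$ has no zeros, and its field lines are the curves $z=\text{const}$. The complement of the axis $z=0$ is foliated by invariant tori, all with rotational transform $\iota$. The value of $\ell$ is immaterial. The total flux can be changed by the scaling $(B,p)\mapsto(cB,c^2p)$.

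The number $\iota$ is *Diophantine* if, for some $\gamma>0$ and some integer $\tau\ge1$,
$$|m\iota+n|\ge\gamma|m|^{-\tau}\qquad(m,n\in\mathbb Z,\ m\neq0).\tag{1.1}$$
It is *badly approximable* if one can take $\tau=1$. Such numbers are dense.

For a displacement $\xi$ put $\delta B_\xi=\operatorname{curl}(\xi\times B)$ and $\delta p_\xi=-\xi\cdot\nabla p$. The linearized force and the second variation of energy are
$$\mathbf L\xi=\operatorname{curl}\delta B_\xi\times B+\operatorname{curl}B\times\delta B_\xi-\nabla\delta p_\xi,$$
$$\delta W(\xi,\eta)=\int_\Omega\delta B_\xi\cdot\delta B_\eta-\eta\cdot(\operatorname{curl}B\times\delta B_\xi)-\delta p_\xi\operatorname{div}\eta .$$
If $\eta$ is tangent to $\partial\Omega$, then $\delta W(\xi,\eta)=-\int\eta\cdot\mathbf L\xi$. We call the equilibrium **stable** if there is $c>0$ such that
$$\delta W(\xi,\xi)\ge c\big(\|\delta B_\xi\|_{L^2}^2+\|\delta p_\xi\|_{L^2}^2\big)$$
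for all smooth $\xi$ tangent to $\partial\Omega$. This is a strict form of the fixed-wall energy principle [BFKK], without the compression term.

**Theorem A (persistence).** *Let $(\Omega,g)$ carry a stable equilibrium of type $(\iota,P)$. Assume that either*

*(I) $\iota$ is Diophantine and $P'$ has no zeros, or*

*(II) $\iota$ is badly approximable and $P$ is constant.*

*There is an integer $r$ with the following property. If the smooth metric $\hat g$ and the smooth profile $\hat P$ (constant in case II) are sufficiently $C^r$-close to $g$ and $P$, then $(\Omega,\hat g)$ carries a stable equilibrium of type $(\iota,\hat P)$. Its coordinate map tends to $X$ in $C^4$ as $(\hat g,\hat P)\to(g,P)$ in $C^r$.*

Pulling back the Euclidean metric, we see that this covers every small deformation of a domain in $\mathbb R^3$.

**Theorem B (open sets of domains).** *Let $\Gamma\subset\mathbb R^3$ be any smooth embedded closed curve, and let $\Omega_\varepsilon$ be the closed tube of radius $\varepsilon$ around it.*

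*(i) Let $P_0$ be any smooth profile such that $P_0'$ has no zeros. There are $\iota$ and $\beta>0$ such that, for all small $\varepsilon$, the tube $\Omega_\varepsilon$ carries a stable equilibrium of type $(\iota,\beta\varepsilon^{-2}P_0)$.*

*(ii) There is $\iota$ such that, for all small $\varepsilon$, the tube $\Omega_\varepsilon$ carries a stable Beltrami field of type $(\iota,0)$ with $\operatorname{curl}B=\lambda(\psi)B$, where $\lambda'$ has no zeros.*

*For each such $\varepsilon$, the same conclusions hold on every smooth domain sufficiently $C^r$-close to $\Omega_\varepsilon$, for a fixed finite $r$.*

After rescaling $B$, the pressure in (i) is exactly $P_0(\psi)$. Thus every knot class contains an open set of domains on which the Kruskal–Kulsrud problem has a smooth, stable solution with pressure peaked on the axis. To our knowledge no such open set was known, even near an axisymmetric torus. Part (ii) contrasts with the theorem that a generic *prescribed* factor admits no nontrivial Beltrami field [EP2].

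**Theorem C (obstruction).** *Let $(B,p)$ be a stable equilibrium with $p$ constant and $dp\ne0$ on $\partial\Omega$. Let $\iota(\psi)$ be its rotational transform near $\partial\Omega$. Let $\mathcal R$ be the space of $f\in C^\infty(\partial\Omega)$ for which the problem $\mathbf L\xi=0$, $\xi\cdot n=f$ has a smooth solution.*

*(i) If $\iota$ is not Diophantine on $\partial\Omega$, or if $\iota'\neq0$ on $\partial\Omega$, then $\mathcal R$ is meagre.*

*(ii) If the equilibrium has type $(\iota,P)$ with $\iota$ Diophantine, then $\mathcal R=C^\infty(\partial\Omega)$.*

Suppose a smooth family of embeddings transports the flux form and the pressure to a family of equilibria. Its generator then solves $\mathbf L\xi=0$. So in case (i), a generic boundary velocity is realized by no such family. Section 7 gives an explicit tokamak to which this applies. We do not treat nonconstant transforms that are Diophantine and shear-free at the boundary.

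### Method

With constant transform, differentiation along the field lines commutes with a torus action, and stability then controls all tangential derivatives of the linearized solution. Coercivity of this kind and a Nash–Moser scheme with quadratic error [Z] are also used in [EPP], where no boundary condition is imposed.

A prescribed boundary changes the analysis. A boundary mode of frequency $m$ can create a boundary layer of width $m^{-2}$ or less, so a normal derivative costs more than a tangential one. We therefore use anisotropic norms, together with a div–curl estimate valid both at the boundary and across the axis. The algebra of the second variation is classical [H, Me].

## 2. The equation in flux coordinates

In Sections 2–6, $\iota$ satisfies (1.1). Vector calculus and integrals on $M$ refer to the flat metric, and $\|\cdot\|$ is the $L^2$ norm.

Put $e=\partial_t$ and write $V=V_\perp+V_ee$. We call $V$ *horizontal* if $V_e=0$. We use the notation $iV=e\times V$, $V\wedge V'=iV\cdot V'$ and $\operatorname{rot}V=e\cdot\operatorname{curl}V$. We regard $z$ as the field $\nabla\psi$, so that $iz=\partial_\theta$.

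Rotations in $z$ and translations in $t$ generate an isometric action of a two-torus $\mathbb T$ on $M$. Let $T_1,T_2$ be the Lie derivatives along $\partial_\theta,\partial_t$, and let $\langle\cdot\rangle$ be the average over $\mathbb T$. Smooth invariant functions are smooth functions of $\psi$, and a prime denotes $d/d\psi$. On the Fourier mode $(m,n)$,
$$T_1=im,\qquad T_2=2\pi i(m\iota+n)/\ell .$$
Hence $\partial_t^{-1}$ is defined on tensors of mean zero and costs $\tau$ derivatives $T_1$.

For a metric $G$ on $M$ put
$$J=\sqrt{\det G},\qquad A=G/J,\qquad b=Ae,\qquad j=\operatorname{curl}b .$$
The field $B=e/J$ has flux form $dx\wedge dy$, dual one-form $b$, and $G$-curl $j/J$. So $(B,P(\psi))$ is an equilibrium for $G$ exactly when the horizontal field
$$F=F(G,P)=j\times e-JP'z=\partial_tb-\nabla b_e-JP'z\tag{2.1}$$
vanishes. For every $G$ we have $iz\cdot F=\partial_t(iz\cdot b)-\partial_\theta b_e$, and therefore
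$$\langle iz\cdot F\rangle=0.\tag{2.2}$$

Define
$$\lambda=\langle j_e\rangle,\qquad\sigma=\nabla\partial_t^{-1}(J-\langle J\rangle)+\langle J\rangle e,\qquad j^*=\lambda e+P'\sigma\times z .$$
Then
$$\sigma_e=J,\quad\partial_t\sigma=\nabla J-\langle J\rangle'z,\quad\operatorname{div}j^*=0,\quad j^*\times e=JP'z,\quad\langle j^*_e\rangle=\lambda.\tag{2.3}$$
The difference $E=j-j^*$ satisfies $E\times e=F$, $\operatorname{div}E=0$ and $\langle E_e\rangle=0$. Thus
$$E=iF-\big(\partial_t^{-1}\operatorname{div}(iF)\big)e.\tag{2.4}$$

Let $\mathcal X$ be the space of smooth horizontal fields tangent to $\partial M$. For any horizontal $\zeta$ put
$$Q=\operatorname{curl}(\zeta\times e)=\partial_t\zeta-(\operatorname{div}\zeta)e,\qquad s=z\cdot\zeta,\qquad U=(Q,P's),$$
with a subscript $\zeta$ when needed. Direct differentiation gives
$$\partial_ts=z\cdot Q,\qquad\nabla_\perp s=-Q_ez+iT_1\zeta.\tag{2.5}$$
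Finally, set
$$L\zeta=\operatorname{curl}(AQ)\times e+j^*\times Q+J\nabla(P's).$$
This field is horizontal, by (2.3) and (2.5).

**Lemma 2.1.** *For every smooth horizontal $\zeta$,*
$$D_GF[\mathcal L_\zeta G]=L\zeta+E\times Q+\mathcal L_\zeta F,\tag{2.6}$$
*where $\mathcal L_\zeta F=\zeta\cdot\nabla F+(D\zeta)^TF+F\operatorname{div}\zeta$. For $\eta\in\mathcal X$ we have $-\int L\zeta\cdot\eta=W(\zeta,\eta)$, where*
$$W(\zeta,\eta)=\int AQ_\zeta\cdot Q_\eta+\lambda\,\eta\wedge\partial_t\zeta-P'\sigma\cdot(s_\eta Q_\zeta+s_\zeta Q_\eta)+P'\langle J\rangle's_\zeta s_\eta.\tag{2.7}$$

*Proof.* The covector density $F$ is built naturally from the metric $G$, the vector density $e$ and the function $P(\psi)$. The Lie derivatives of the last two along $\zeta$ are $-Q$ and $P's$. Differentiating the naturality relation gives (2.6).

For (2.7), the first term of $L$ gives $\int AQ_\zeta\cdot Q_\eta$, because $\eta\times e$ is normal to $\partial M$. Next,
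$$-\eta\cdot(j^*\times Q_\zeta)=\lambda\,\eta\wedge\partial_t\zeta-P'(\sigma\cdot Q_\zeta)s_\eta+P'(\sigma\cdot\eta)\partial_ts_\zeta .$$
The pressure term gives $\int P's_\zeta(J\operatorname{div}\eta+\eta\cdot\nabla J)$. Integrate the term containing $\partial_ts_\zeta$ by parts and use the first two identities in (2.3). ∎

We call $(G,P)$ **$c$-stable** if $W(\zeta,\zeta)\ge c\|U\|^2$ on $\mathcal X$. Suppose $F=0$, and let $\zeta$ be the horizontal part of $\xi$. Then $j=j^*$, $\delta B_\xi=Q/J$, $\delta p_\xi=-P's$, and $L\zeta/J$ is the one-form dual to $\mathbf L\xi$. So an equilibrium is stable exactly when $(G,P)$ is $c$-stable for some $c>0$.

**Lemma 2.2.** *For any smooth function $\lambda(\psi)$ and any $\zeta\in\mathcal X$,*
$$\Big|\int\lambda\,\zeta\wedge\partial_t\zeta\Big|\le C\sup(|\lambda|+|\lambda'|)\,\|Q_\perp\|\|Q_e\|+C\sup|\lambda'|\,\|Q_\perp\|\|s\| .$$
*If $\tau=1$, the factor $\|s\|$ may be replaced by $\|Q_\perp\|$.*

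*Proof.* On each disc take the orthogonal decomposition $\zeta=\nabla_\perp f+i\nabla_\perp h$, with Neumann condition for $f$ and Dirichlet condition for $h$. Then $\|\nabla_\perp f\|\le C\|Q_e\|$, and both $\|\nabla_\perp\partial_tf\|$ and $\|\nabla_\perp\partial_th\|$ are at most $\|Q_\perp\|$. After an integration by parts in $t$, the terms containing $f$ are bounded by $C\sup|\lambda|\|Q_\perp\|\|Q_e\|$. The remaining term is
$$\int\lambda\,\nabla_\perp h\wedge\nabla_\perp\partial_th=\int\lambda'\,\partial_\theta h\,\partial_th .$$
The first claim follows from $\partial_\theta h=z\cdot\nabla_\perp f-s$ and $\|\partial_th\|\le C\|Q_\perp\|$.

If $\tau=1$, then $|T_1T_2|\ge2\pi\gamma/\ell$ on all modes with $m\ne0$. By Parseval, the last integral is then at most $C\sup|\lambda'|\|\partial_\theta\partial_th\|^2\le C\sup|\lambda'|\|Q_\perp\|^2$. ∎

Let $r\ge\tau+3$ be an integer, to be fixed in Section 5, and let $K\ge2$. We call $(G,P)$ **$K$-bounded** if $\|G\|_{C^r}$, $\|G^{-1}\|_{C^0}$ and $\|P\|_{C^r}$ are at most $K$, and either

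- (I) $|P'|\ge1/K$, or
- (II) $P'=0$ and $\tau=1$.

**Lemma 2.3.** *There is $m_0$ with the following property. Let $(G,P)$ be $K$-bounded and $K^{-1}$-stable. Then every pair within $C^{\tau+3}$-distance $K^{-m_0}$ of it, with constant profile in case (II), is $(2K)^{-1}$-stable.*

*Proof.* The coefficients $A,\lambda,\lambda',P',\sigma,\langle J\rangle'$, in the supremum norm, are Lipschitz functions of $(G,P)\in C^{\tau+3}$, with Lipschitz constant polynomial in $K$. In case (I) we also have $\|s\|\le K\|U\|$. Apply (2.7) and Lemma 2.2 to the difference of the two forms. ∎

## 3. Anisotropic norms

Put $N=2\tau+2$. Give the derivative $\nabla^lT^\alpha$ the *weight* $l+|\alpha|/N$. For $w\in N^{-1}\mathbb N_0$, let $\|u\|_w$ and $|u|_w$ be the largest $L^2$ norm and the largest supremum norm of the derivatives of $u$ of weight at most $w$. The $T$'s commute with $\nabla$, and
$$|u|_w\le C\|u\|_{w+2},\qquad\|\partial_t^{-1}u\|_w\le C\|u\|_{w+\tau/N}.\tag{3.1}$$

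**Lemma 3.1.** *There are smoothing operators $S_\Lambda$, $\Lambda\ge1$, such that for integers $k\geq0$*
$$|S_\Lambda u|_w\le C\Lambda^{w-k}|u|_k\quad(w\ge k),\qquad|u-S_\Lambda u|_w\le C\Lambda^{w-k}|u|_k\quad(w\le k).$$
*On $\mathcal X$ they can be chosen to take values in $\mathcal X$.*

*Proof.* Let $S^0$ be radial Seeley extension [Se], followed by convolution at scale $\Lambda^{-1}$ and restriction to $M$. We use a radial Schwartz kernel whose Fourier transform is $1$ near $0$. Then $S^0$ commutes with $\mathbb T$ and obeys the usual smoothing estimates in the spaces $C^l$. Let $S^1$ be the analogous convolution over $\mathbb T$ at scale $\Lambda^{-1/N}$. Put $S_\Lambda=S^1S^0$.

Consider $\nabla^lT^\alpha S_\Lambda u$. If $l\ge k$, it is bounded by $C\Lambda^{|\alpha|/N}\Lambda^{l-k}|u|_k$. If $l<k$, then $\nabla^lS^0u$ has $N(k-l)$ tangential derivatives bounded by $C|u|_k$, and each further one costs $\Lambda^{1/N}$. This proves the first estimate. The second follows in the same way from $1-S_\Lambda=(1-S^1)+S^1(1-S^0)$.

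For $u\in\mathcal X$, the boundary value $\phi$ of $z\cdot S_\Lambda u$ equals that of $S^1(z\cdot(S^0-1)u)$. Hence $|T^\alpha\phi|\le C\Lambda^{|\alpha|/N-k}|u|_k$ for all $\alpha$. Subtract $\chi(\Lambda(1-|z|))\phi z$ from $S_\Lambda u$, where $\chi(0)=1$ and $\chi$ vanishes on $[\frac12,\infty)$. This restores tangency and preserves both estimates. ∎

Optimizing in $\Lambda$ gives, for integers $l<k$ and $l\le w\le k$,
$$|u|_w\le C|u|_l^{(k-w)/(k-l)}|u|_k^{(w-l)/(k-l)}.\tag{3.2}$$
Weights add in the Leibniz and chain rules. So (3.2) yields the usual estimates
$$|uv|_k\le C(|u|_k|v|_0+|u|_0|v|_k),\qquad|h(\cdot,u)|_k\le C(1+|u|_k)\tag{3.3}$$
for smooth $h$. The last constant is polynomial in $|u|_0$ and in the $C^{Nk}$ norm of $h$ on the graph of $u$.

## 4. The linear problem

**Proposition 4.1.** *Let $(G,P)$ be $c$-stable. Let $f$ be a smooth horizontal field with $\langle iz\cdot f\rangle=0$. Then there is $\zeta\in\mathcal X$ with $L\zeta=-f$ and*
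$$|\zeta|_k\le C_k\big(|f|_{k+4}+|G|_{k+8}|f|_1\big)\qquad(k=0,1,\dots).$$
*The constant $C_k$ is bounded by a polynomial in $1/c$, $|G|_8$, $|G^{-1}|_0$ and $\|P\|_{C^{k+5}}$.*

The equation will determine $\operatorname{curl}(AQ)$ except for the mean of its $e$-component. The next lemma shows that this is enough. Put $\Pi V=\langle V_\perp\rangle$. This is an orthogonal projection that commutes with the flat Laplacian and with multiplication by functions of $\psi$. It satisfies
$$\operatorname{curl}\Pi V=\langle\operatorname{rot}V\rangle e,\qquad\Pi Q=0.$$

**Lemma 4.2.** *Suppose $R,T_1R,T_2R\in H^k$, $\operatorname{div}R=0$ and $\Pi R=0$. Put $V=(1-\Pi)AR$, and suppose $\operatorname{curl}V\in H^k$. Then $R\in H^{k+1}$ and*
$$\|R\|_{H^{k+1}}\le C\big(\|\operatorname{curl}V\|_{H^k}+\|TR\|_{H^k}+\Sigma\big),\qquad\Sigma=\sum_{l=0}^k(1+\|A\|_{C^{k+1-l}})\|R\|_{H^l}.$$
*The constant is polynomial in $|A|_0$ and $|A^{-1}|_0$.*

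*Proof.* *The interior, including the axis.* First let $R$ be smooth and supported in $|z|<1$, with $\Pi R=0$ but with arbitrary divergence. By the properties of $\Pi$,
$$\begin{aligned}(\nabla^{k+1}R,\nabla^{k+1}(AR))&=(\nabla^{k+1}R,\nabla^{k+1}V)\\&=(\nabla^k\operatorname{div}R,\nabla^k\operatorname{div}V)+(\nabla^k\operatorname{curl}R,\nabla^k\operatorname{curl}V).\end{aligned}$$
Positivity of $A$ and the Leibniz rule give
$$\|R\|_{H^{k+1}}\le C(\|\operatorname{div}R\|_{H^k}+\|\operatorname{curl}V\|_{H^k}+\Sigma).$$
For the given $R$, apply this to mollifications of $\chi(\psi)R$ by a radial kernel. Here $\chi$ is a cutoff equal to $1$ on $|z|\le\frac23$. Such mollifiers commute with $\Pi$. By Friedrichs' lemma, their commutators with $A$, applied to an $H^k$ field, tend to zero in $H^{k+1}$. This proves the claim on $|z|\le\frac23$.

*The collar $\frac12\le\rho=|z|\le1$.* Use polar components. For fixed $\rho$, the map
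$$\mathcal B(\rho):R\mapsto(R_\rho,V_\theta,V_e)$$
acts on $\ker\Pi\subset L^2(\mathbb T;\mathbb R^3)$. It is block triangular. Its diagonal blocks are the identity and the compression of $A$ to tangential fields in $\ker\Pi$. It is therefore invertible, with a polynomial bound on the inverse. Also $\|\partial_\rho^l\mathcal B\|\le C(1+\|A\|_{C^l})$.

With $Y=\operatorname{curl}V$ we have
$$\partial_\rho(\rho R_\rho)=-\partial_\theta R_\theta-\rho\partial_tR_e,\qquad\partial_\rho(\rho V_\theta)=\rho Y_e+\partial_\theta V_\rho,\qquad\partial_\rho V_e=\partial_tV_\rho-Y_\theta.$$
These identities bound $\partial_\rho(\mathcal BR)$ in $H^k$ by the stated quantity. Differentiating $k$ more times in $\rho$ and inverting $\mathcal B$ bounds $\partial_\rho^{k+1}R$. Every other derivative of order $k+1$ contains a tangential derivative. ∎

*Proof of Proposition 4.1.* Let $\mathcal C$ be the list of coefficients consisting of $A$, $P'\sigma$, $j^*$, $\nabla j^*$, and the products of $J,\nabla J$ with $P',P''$. By (3.1) and (3.3), $|\mathcal C|_k\le C_k(1+|G|_{k+5})$. We shall prove that, for every weight $w$,
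$$\|U\|_w\le C\|f\|_{w+1}+C\sum_{w'<w}(1+|\mathcal C|_{w-w'})\|U\|_{w'}.\tag{4.1}$$

*Step 1: a weak solution with tangential regularity.* Let $\mathcal X_0=\{\zeta\in\mathcal X:\langle iz\cdot\zeta\rangle=0\}$. On this space
$$\zeta=\partial_t^{-1}Q_\perp-z\int_0^1\langle Q_e\rangle(\rho z)\,\rho\,d\rho,\qquad\text{so}\qquad\|\zeta\|_w\le C\|Q\|_{w+\tau/N}.\tag{4.2}$$
In particular $W$ is positive definite on $\mathcal X_0$.

Choose increasing finite-dimensional $\mathbb T$-invariant subspaces of $\mathcal X_0$ whose union is $C^\infty$-dense. For example, take spans of Fourier components of a countable dense set. In each subspace solve $W(\zeta,\eta)=(f,\eta)$ for all $\eta$ in that subspace.

Write $W(\zeta,\eta)=\int\mathcal AU_\zeta\cdot U_\eta+W_0(\zeta,\eta)$. Here $\mathcal A$ has entries from $A$ and $\sigma$; we add $\sigma$ to the list $\mathcal C$. The form $W_0$ consists of the second and fourth terms of (2.7), and is $\mathbb T$-invariant. Testing with $(-1)^{|\alpha|}T^{2\alpha}\zeta$ gives
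$$c\|T^\alpha U\|^2\le(T^\alpha f,T^\alpha\zeta)-([T^\alpha,\mathcal A]U,T^\alpha U).$$
Use (4.2) and move $\partial_t^{-1}$ onto $f$. The first term on the right is then at most $C\|f\|_{(|\alpha|+\tau)/N}\|T^\alpha Q\|$. The commutator contains only lower tangential derivatives of $U$. By induction, all $T^\alpha U$ and $T^\alpha\zeta$ are bounded in $L^2$, uniformly in the subspace.

Pass to a weak limit. By (2.5), the limit has $s\in H_0^1$. It satisfies $W(\zeta,\eta)=(f,\eta)$ for all $\eta\in\mathcal X_0$. Both sides vanish for $\eta=h(\psi)iz$, so the identity holds on all of $\mathcal X$. Thus $L\zeta=-f$ in distributions.

For the tangential estimate to pass to the limit with the norms of the limit on its right side, note that the convergence is strong. Indeed, the Galerkin solutions are successive $W$-orthogonal projections of one another and are bounded. They are therefore Cauchy for $W$, so $U$ converges in $L^2$. By interpolation every $T^\alpha U$ converges in $L^2$. Hence purely tangential derivatives of weight $w$ obey the bound in (4.1).

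*Step 2: the curl of $AQ$.* Put
$$Y=\operatorname{curl}((1-\Pi)AQ),\qquad Z=f+j^*\times Q+J\nabla(P's).$$
The equation says $\operatorname{curl}(AQ)\times e=-Z$. Since a curl is divergence free,
$$Y=-e\times Z-(\partial_t^{-1}\operatorname{rot}Z)e.$$
Moreover,
$$\operatorname{rot}Z=\operatorname{rot}f+Q\cdot\nabla j_e^*-j^*\cdot\nabla Q_e+e\cdot(\nabla J\times\nabla(P's)).$$
By (2.3), $j^*\cdot\nabla=j_e^*\partial_t+JP'\partial_\theta$ is tangential. By (2.5) and (4.2), $s$ and $\nabla s$ cost at most $\tau+1$ tangential derivatives of $Q$. So $Y$ costs at most $2\tau+1=N-1$ tangential derivatives of $Q$, and no other derivative. For $w\ge1$ this gives
$$\|Y\|_{w-1}+\|\nabla(P's)\|_{w-1}\le C\|f\|_{w+1}+C\sum_{w'<w}(1+|\mathcal C|_{w-w'})\|Q\|_{w'}.\tag{4.3}$$

*Step 3: induction on the weight.* Assume $\|U\|_{w'}<\infty$ for all $w'<w$. Consider a derivative $\nabla^lT^\alpha$ of weight $w$ with $l\ge1$. Its action on $P's$ is controlled by (4.3). For $Q$, apply Lemma 4.2 with $R=T^\alpha Q$ and $k=l-1$, using
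$$\operatorname{curl}((1-\Pi)AT^\alpha Q)=T^\alpha Y-\operatorname{curl}((1-\Pi)[T^\alpha,A]Q).$$
In each resulting term, the derivative of $Q$ has some weight $w'<w$, and the derivative of the coefficient has weight at most $w-w'$. This proves (4.1) and shows that $\|U\|_w$ is finite. Hence $\zeta$ is smooth up to the boundary. It lies in $\mathcal X$ because $s\in H_0^1$.

*Step 4: the tame estimate.* Iterating (4.1) bounds $\|U\|_k$ by finitely many terms
$$C|f|_{w_0+1}\prod_{l\ge1}(1+|\mathcal C|_{w_l}),\qquad\sum_{l\ge0}w_l=k.$$
By (3.2) and Young's inequality, each is at most $C(|f|_{k+1}+|\mathcal C|_k|f|_1)$. Finally, $|\zeta|_k\le C\|Q\|_{k+3}$. All constants above have the stated polynomial dependence. ∎

## 5. From approximate to exact equilibria

**Theorem 5.1.** *There are integers $r=r(\tau)$ and $m_1=m_1(\iota,\ell)$ with the following property. Let $(G,P)$ be smooth, $K$-bounded and $K^{-1}$-stable, with $|F(G,P)|_0\le K^{-m_1}$. Then there is a smooth diffeomorphism $\Phi$ of $M$ such that*
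$$F(\Phi^*G,P)=0,\qquad\|\Phi-\mathrm{id}\|_{C^4}\le|F(G,P)|_0^{1/2},$$
*and $(\Phi^*G,P)$ is $(2K)^{-1}$-stable. In particular, $(M,G)$ carries a stable equilibrium of type $(\iota,P)$.*

*Proof.* For $v\in\mathcal X$ put
$$\Phi_v(z,t)=\Big(\frac{z+v}{\sqrt{1+|v|^2}},\,t\Big),\qquad\mathcal F(v)=F(\Phi_v^*G,P).$$
The first component $Z$ satisfies
$$|Z|^2-1=\frac{|z|^2-1+2z\cdot v}{1+|v|^2}.$$
So $\Phi_v$ preserves $\partial M$, and it is a diffeomorphism of $M$ when $v$ is $C^1$-small. The same identity shows that the pointwise relation $(\partial_v\Phi_v)u=(D\Phi_v)\zeta$ is a bijection between $u\in\mathcal X$ and $\zeta\in\mathcal X$. The variation of $\Phi_v^*G$ in the direction $u$ is $\mathcal L_\zeta\Phi_v^*G$.

Let $d=\tau+9$. We work in a ball $|v|_{2d}\le\delta$, where $\delta$ is a negative power of $K$ chosen so that Lemma 2.3 applies to $\Phi_v^*G$. By (2.2) and Proposition 4.1, we can solve $L\zeta=-\mathcal F(v)$ for the metric $\Phi_v^*G$. Let $u=u(v)$ correspond to $\zeta$. From (3.3), (2.4) and (2.6) we get
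$$|\mathcal F(v)|_k\le C_k(1+|v|_{k+d}),\qquad|u|_k\le C_k\big(|\mathcal F(v)|_{k+d}+|v|_{k+d}|\mathcal F(v)|_d\big),\tag{5.1}$$
$$|\mathcal F(v)+D\mathcal F(v)u|_0\le C|\mathcal F(v)|_d|u|_1.\tag{5.2}$$
Since $\mathcal F$ is a second-order differential operator, we also have, within the ball,
$$|D\mathcal F(v)h|_0\le C|h|_2,\qquad|\mathcal F(v+h)-\mathcal F(v)-D\mathcal F(v)h|_0\le C|h|_2^2.\tag{5.3}$$

Put $a=4d+2$ and $k_1=d+60d(1+a)$. Choose $r$ so large that all these constants with $k\le k_1$ are polynomial in $K$.

We may assume $\mathcal F(0)\ne0$. Define
$$\Lambda_0=|\mathcal F(0)|_0^{-1},\quad\Lambda_{n+1}=\Lambda_n^{3/2},\quad v_0=0,\quad v_{n+1}=v_n+S_{\Lambda_n}u_n,\quad u_n=u(v_n).$$
We claim that, if $\Lambda_0$ exceeds a suitable power of $K$, then
$$|v_n|_{2d}\le\delta,\qquad|\mathcal F(v_n)|_0\le\Lambda_n^{-1},\qquad1+|v_n|_{k_1}\le\Lambda_n^a.\tag{5.4}$$

Assume this up to step $n$. Interpolation gives $|\mathcal F(v_n)|_{3d}\le C\Lambda_n^{-19/20}$ and $|v_n|_{3d}\le C\Lambda_n^{1/20}$. Hence
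$$|u_n|_{2d}\le C\Lambda_n^{-9/10}.$$
Summing gives $|v_{n+1}|_{2d}\le C\Lambda_0^{-9/10}\le\delta$. By (5.2), (5.3) and Lemma 3.1,
$$|\mathcal F(v_{n+1})|_0\le C\big(|\mathcal F(v_n)|_d|u_n|_1+\Lambda_n^{-1}|u_n|_3+|u_n|_2^2\big)\le C\Lambda_n^{-9/5}\le\Lambda_{n+1}^{-1}.$$
For every $k\ge2d$, (5.1) and Lemma 3.1 give
$$1+|v_{n+1}|_k\le C_k\Lambda_n^{2d}(1+|v_n|_k).\tag{5.5}$$
Taking $k=k_1$ closes the induction, because $a/2=2d+1$.

For any fixed $k$, we have $C_k\le\Lambda_n$ for large $n$. So (5.5) gives $1+|v_n|_k\le C_k'\Lambda_n^a$, with the same exponent $a$ for all $k$. Repeating the interpolation with $k$ large gives $|u_n|_l\le C_l''\Lambda_n^{-9/10}$ for every $l$.

Thus $v_n$ converges in $C^\infty$ to some $v$ with $\mathcal F(v)=0$ and $|v|_{2d}\le C\Lambda_0^{-9/10}$. Take $\Phi=\Phi_v$ and enlarge $m_1$ if necessary. ∎

**Proof of Theorem A.** Put $G=X^*\hat g$. By Lemma 2.3 there is a fixed $K$ such that $(G,\hat P)$ is $K$-bounded and $K^{-1}$-stable for all data $C^r$-close to $(g,P)$. Moreover, $F(G,\hat P)\to F(X^*g,P)=0$ uniformly as the data converge. Apply Theorem 5.1. ∎

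## 6. Thin tubes: proof of Theorem B

Parametrize $\Gamma$ by arclength, and let $\ell$ be its length. Let $n(t):\mathbb C\to\Gamma'(t)^\perp$ be a positively oriented parallel orthonormal frame of the normal bundle. Then $n(t+\ell)=n(t)e^{i\Theta}$ for some $\Theta$.

We shall choose a badly approximable $\iota$. Put $\omega=(2\pi\iota-\Theta)/\ell$. For small $\varepsilon$, the map
$$(z,t)\mapsto\Gamma(t)+\varepsilon n(t)e^{i\omega t}z$$
is a diffeomorphism $M\to\Omega_\varepsilon$. It pulls the Euclidean metric back to
$$g_\varepsilon=(1-\varepsilon\kappa\cdot z)^2dt^2+\varepsilon^2|dz+i\omega z\,dt|^2,$$
where $\kappa(t)$ is defined by $\Gamma''=ne^{i\omega t}\kappa$. We have
$$\kappa=\sum_{n\in\mathbb Z}\kappa_ne^{i\nu_nt},\qquad\nu_n=\mu_n-\omega\ne0,\qquad\mu_n=(2\pi n-\Theta)/\ell.$$
The coefficients $\kappa_n$ decay rapidly and do not depend on $\omega$.

Take $P=\beta\varepsilon^{-2}P_0$ with $0\le\beta\le1$. The value $\beta=0$ corresponds to part (ii). All error terms below hold with any fixed number of derivatives, uniformly in $\beta$.

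### 6.1 Approximate solutions of every order

Let $G$ be the pullback of $g_\varepsilon$ by a diffeomorphism $(z,t)\mapsto(Z(z,t),t)$ of $M$. Write $DZ$ for the derivative in $z$, and put
$$H=1-\varepsilon\kappa\cdot Z,\qquad V=\partial_tZ+i\omega Z,\qquad\hat J=H\det DZ.$$
Then $J=\varepsilon^2\hat J$ and
$$AQ\cdot Q=\frac{\varepsilon^{-2}H^2Q_e^2+|DZ\,Q_\perp+Q_eV|^2}{\hat J},\qquad b_\perp=\frac{DZ^TV}{\hat J},\qquad b_e=\frac{\varepsilon^{-2}H^2+|V|^2}{\hat J}.\tag{6.1}$$
By (2.1), we have $F=0$ if there are functions $q(z,t)$ and $\alpha(t)$ with
$$\partial_tb_\perp-\nabla_\perp(q+|V|^2/\hat J)-\beta\hat JP_0'z=0,\tag{6.2}$$
$$H=(\alpha+\varepsilon^2q)\det DZ,\qquad|Z|^2=1\ \text{ on }\partial M.\tag{6.3}$$

We solve this system in formal powers of $\varepsilon$, starting from
$$Z_0=z,\qquad\alpha_0=1,\qquad q_0=-\omega^2|z|^2-\beta P_0.$$
At order $k\ge1$, (6.3) prescribes $\operatorname{div}Z_k+\alpha_k$ in $M$ and $z\cdot Z_k$ on $\partial M$, in terms of lower orders. There is a unique $\alpha_k(t)$ for which the resulting Neumann problem is solvable on each disc. This gives a particular solution $\nabla_\perp f$. We set
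$$Z_k=\nabla_\perp f+i\nabla_\perp h,\qquad h|_{\partial M}=0.$$

Applying $\operatorname{rot}$ to the left side of (6.2) gives
$$\partial_t\operatorname{rot}b_\perp+\beta P_0'\,\partial_\theta\hat J.\tag{6.4}$$
This has mean zero for every $Z$. The term $\zeta=i\nabla_\perp h$ does not affect $\hat J$ at order $k$. It changes $b_\perp$ at that order by
$$\partial_t\zeta+2i\omega\zeta+\omega\nabla_\perp(\zeta\cdot iz).$$
So it changes (6.4) at order $k$ by $\partial_t^2\Delta_\perp h$. The Dirichlet inverse of $\Delta_\perp$ commutes with $\mathbb T$. Hence there is a unique smooth $h$ of mean zero that makes (6.4) vanish at order $k$. What remains of (6.2) at this order is a gradient on each disc. It determines $q_k$, normalized by $q_k(0,t)=0$.

Truncate the series at order $k_0\geq2$. On $\partial M$ we then have $|Z|^2=1+\varepsilon^{k_0+1}\phi$, where $\phi$ is polynomial in $\varepsilon$. Extend its coefficients smoothly to $M$, and divide $Z$ by $(1+\varepsilon^{k_0+1}\phi)^{1/2}$. This gives an actual diffeomorphism of $M$, for which
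$$F(G,P)=O(\varepsilon^{k_0-1}).\tag{6.5}$$

### 6.2 The magnetic well

At first order, $\alpha_1=0$, the field $Z_1$ is tangent to $\partial M$, and
$$\operatorname{div}Z_1=-\kappa\cdot z,\qquad\partial_t^2\operatorname{rot}Z_1=-4\omega\,\partial_t\kappa\cdot z+2\beta P_0'\,\kappa\cdot iz.$$
Using $\operatorname{div}+i\operatorname{rot}=2\partial_z$, we find
$$Z_1=a(|z|^2-1)+\bar cz^2-c+O(\beta),\qquad a=-\frac\kappa4-i\omega\partial_t^{-1}\kappa,\quad c=-\frac\kappa8+\frac{i\omega}2\partial_t^{-1}\kappa.\tag{6.6}$$
By (6.3),
$$\hat J=\frac{H^2}{\alpha+\varepsilon^2q}=1-2\varepsilon\kappa\cdot z+\varepsilon^2\big((\kappa\cdot z)^2-2\kappa\cdot Z_1-q_0-\alpha_2\big)+O(\varepsilon^3).$$
Therefore $\langle\hat J\rangle'=\varepsilon^2\big(D(\omega)+O(\beta+\varepsilon)\big)$, where
$$D(\omega)=\langle|\kappa|^2\rangle-4\langle\kappa\cdot a\rangle+2\omega^2=2\omega^2+2\sum_n|\kappa_n|^2\,\frac{\mu_n+\omega}{\mu_n-\omega}.$$

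**The function $D$ takes both signs.** If $\kappa_n\neq0$ for some $n$ with $\mu_n\ne0$, then $D$ has a simple pole at $\mu_n$. Otherwise $D=2\omega^2-2\langle|\kappa|^2\rangle$, and $\kappa\not\equiv0$ because $\Gamma$ is closed. For the unit circle, $D<0$ is Mercier's familiar condition that the safety factor exceed one.

The first-order term of $\operatorname{rot}b_\perp$ is $\partial_t\operatorname{rot}Z_1+4\omega\kappa\cdot z$, which has mean zero. Thus
$$\lambda=2\omega+O(\varepsilon^2).\tag{6.7}$$

### 6.3 Stability and existence

For part (i), choose $\iota$ so that $D(\omega)$ has the sign of $P_0'$. For small $\beta$ and $\varepsilon$,
$$P'\langle J\rangle'\ge c_1\beta\varepsilon^2,\qquad|P'\sigma_\perp|\le C\beta\varepsilon,\qquad|P'\sigma_e|\le C\beta,$$
with $c_1>0$. Put $\mathcal N^2=\|Q_\perp\|^2+\varepsilon^{-2}\|Q_e\|^2$. By (2.7), (6.1), (6.7) and Lemma 2.2 with $\tau=1$,
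$$W(\zeta,\zeta)\ge\big(\tfrac12-C\varepsilon\big)\mathcal N^2-C\beta\varepsilon\|s\|\mathcal N+c_1\beta\varepsilon^2\|s\|^2.$$
Fix $\beta>0$ small. For small $\varepsilon$ we obtain
$$W(\zeta,\zeta)\ge\tfrac14\mathcal N^2+\tfrac12c_1\beta\varepsilon^2\|s\|^2.$$
For $\beta=0$ the same argument gives $W\ge\frac14\mathcal N^2$, with no condition on $D$.

In both cases $(G,P)$ is $K$-bounded and $K^{-1}$-stable with $K=\varepsilon^{-7}$, once $\varepsilon$ is small. The exponent does not depend on $k_0$. Choose $k_0>7m_1+1$; this choice is made after $\iota$ and before $\beta$. By (6.5), Theorem 5.1 gives a stable equilibrium of type $(\iota,P)$ on $\Omega_\varepsilon$. Theorem A gives one on all nearby domains.

### 6.4 The Beltrami factor

Let $\beta=0$. An exact solution has $j=j^*=\lambda e$, that is, $\operatorname{curl}B=\lambda(\psi)B$. It remains to arrange that $\lambda'\ne0$.

For the approximate solution, Stokes' theorem gives $\lambda=\langle iz\cdot b\rangle'$. With $\partial_\theta$ acting on components,
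$$\langle iz\cdot b\rangle=\big\langle\hat J^{-1}(\partial_tZ\cdot\partial_\theta Z+\omega Z\wedge\partial_\theta Z)\big\rangle,\qquad\langle Z\wedge\partial_\theta Z\rangle=2\int_0^\psi\langle\det DZ\rangle.$$
The $\varepsilon^2$-coefficient of $\det DZ$ is $-\kappa\cdot Z_1-q_0-\alpha_2$. Also $\langle\partial_tZ_2\cdot iz\rangle=0$, so $Z_2$ is not needed. By (6.6), the $\varepsilon^2$-coefficient of $\langle iz\cdot b\rangle$ is a polynomial of degree at most two in $|z|^2$. Its $|z|^4$-coefficient is
$$\Xi=-2\langle\dot c\cdot ic\rangle+\frac\omega2\big(\omega^2-\langle\kappa\cdot a\rangle\big)+\langle\kappa\cdot(i\dot c-i\dot a+\omega a+3\omega c)\rangle+\omega\Big(2\langle|\kappa|^2\rangle-\frac D2\Big).$$
The first two terms come from the two summands in the numerator. The third comes from the product of first-order terms, and the fourth from the second-order term of $\hat J^{-1}$. Inserting the Fourier series gives
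$$\Xi(\omega)=-\frac{\omega^3}2-\sum_n|\kappa_n|^2\Big(\frac{5\nu_n}{32}+\frac{3\omega}4+\frac{3\omega^2}{2\nu_n}\Big).$$

This function is meromorphic in $\omega$, and $\Xi(iy)=iy^3/2+O(y)$ as $y\to+\infty$. Its zeros are therefore isolated. Choose a badly approximable $\iota$ with $\Xi(\omega)\ne0$. Then
$$\lambda'=8\Xi\varepsilon^2+O(\varepsilon^3).$$
The correction in Theorem 5.1 has $C^4$ norm $O(\varepsilon^{(k_0-1)/2})$. It changes $\lambda'$ by at most this quantity times a fixed power of $K$. For large $k_0$ the change is $o(\varepsilon^2)$, so $\lambda'$ has no zeros. By the $C^4$ convergence in Theorem A, the same holds on nearby domains. ∎

## 7. The obstruction: proof of Theorem C

For part (ii), choose a horizontal $\zeta_0$ with the required normal component. Since $F=0$, (2.2) and (2.6) give $\langle iz\cdot L\zeta_0\rangle=0$. Proposition 4.1 gives $\zeta\in\mathcal X$ with $L(\zeta_0+\zeta)=0$.

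For part (i) we return to the vector calculus of $(\Omega,g)$. The notation below is independent of Sections 2–6.

**Lemma 7.1.** *Consider a compact region bounded by regular pressure surfaces, in which $dp\neq0$ almost everywhere. Suppose that $\operatorname{curl}B=\lambda_0B+\sigma\times\nabla p$ there, with $\lambda_0$ constant and $\sigma$ smooth. Then $B\lrcorner\,d\sigma^\flat=-w\,dp$, where $w$ is smooth on $\{dp\ne0\}$. The contribution of the region to $\delta W(\xi,\eta)$ is*
$$\int\delta B_\xi\cdot\delta B_\eta-\lambda_0(\eta\times B)\cdot\delta B_\xi+\sigma\cdot(\delta p_\eta\,\delta B_\xi+\delta p_\xi\,\delta B_\eta)+w\,\delta p_\xi\,\delta p_\eta.$$
*No boundary condition on $\xi$ or $\eta$ is needed.*

*Proof.* Force balance gives $\sigma\cdot B=1$. Since $\operatorname{curl}B$ is divergence free, $d\sigma^\flat\wedge dp=0$. Hence $\mathcal L_B\sigma^\flat=B\lrcorner\,d\sigma^\flat$ is a multiple of $dp$. Since $\delta B_\xi\cdot\nabla p=-B\cdot\nabla\delta p_\xi$,
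$$(\sigma\times\nabla p)\times\delta B_\xi=(\sigma\cdot\delta B_\xi)\nabla p+(B\cdot\nabla\delta p_\xi)\sigma.$$
Insert this in $\delta W$, integrate by parts along $B$, and use $\delta B_\eta=[B,\eta]-B\operatorname{div}\eta$. ∎

### The equations near the boundary

Near $\partial\Omega$, the fields $B$ and $\operatorname{curl}B$ commute and span the tangent planes of the pressure tori. The Arnold–Liouville construction [AK, H] gives coordinates $(\psi,\theta,\varphi)$ on a collar $0\le\psi\le\psi_1$, with $\partial\Omega=\{\psi=0\}$ and volume density $J$, such that
$$JB=D:=\partial_\varphi+\iota(\psi)\partial_\theta.$$
The hypotheses of (i) do not depend on the choice of angles. Write $\partial=\partial_\psi$. For $\xi=s\partial_\psi+a\partial_\theta$ modulo $B$, put
$$u=(Ds,\ Da-\iota's,\ \partial s+\partial_\theta a,\ s).$$
Then $J\delta B_\xi=u_1\partial_\psi+u_2\partial_\theta-u_3D$ and $\delta p_\xi=-p'u_4$.

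Lemma 7.1 applies in the collar with $\lambda_0=0$. If $\xi$ or $\eta$ is supported there, it gives
$$\delta W(\xi,\eta)=\int\mathcal Mu_\xi\cdot u_\eta\,d\psi\,d\theta\,d\varphi.$$
Here $\mathcal M$ is smooth and symmetric, and its upper left $3\times3$ block is positive definite.

Let $\mathbf L\xi=0$ and put $v=\mathcal Mu$. The definition of $u$ and the Euler–Lagrange equations give
$$u_1=Du_4,\qquad\partial u_1=Du_3-\partial_\theta u_2,\qquad\partial_\theta v_3=-Dv_2,\qquad\partial v_3=v_4-Dv_1-\iota'v_2.\tag{7.1}$$
Put $y=(u_1,v_2,v_3,u_4)$. By positivity of the block, both $u$ and $v$ are obtained from $y$ by multiplication by fixed smooth matrices.

Suppose now that $\mathcal R$ is not meagre. The normal trace is a continuous linear map on the Fréchet space of smooth solutions of $\mathbf L\xi=0$. By the open mapping theorem it is surjective and open.

For integers $m\geq1$ and $n$ put $\Delta(\psi)=\iota(\psi)+n/m$. For each $l$ there is then an exponent $r_l$ with the following property. Whenever $|\Delta(0)|\le1$, there is a smooth complex solution with
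$$u_4|_{\psi=0}=e^{i(m\theta+n\varphi)},\qquad\|y\|_{C^l}\le C_lm^{r_l}.\tag{7.2}$$

### Step 1: stability forces a boundary layer

Let $m$ be large, and let $d>0$ satisfy $|\Delta(0)|\le d\le1/m$. Define a comparison field $\xi_0$ by
$$s=\chi(\psi/d)e^{i(m\theta+n\varphi)},\qquad a=-\frac{\partial s}{im},$$
where $\chi(0)=1$ and $\chi$ vanishes on $[1,\infty)$. Then
$$u_{\xi_0}=(im\Delta s,\ -\Delta\,\partial s-\iota's,\ 0,\ s).$$
This is uniformly bounded and supported in $\psi\le d$.

The field $\eta=\xi-\xi_0$ is tangent to $\partial\Omega$, so $\delta W(\eta,\bar\eta)=-\delta W(\xi_0,\bar\eta)$. Stability gives $\|u_\eta\|\le C\|u_{\xi_0}\|$ on the collar. Hence
$$\|y\|_{L^2}^2\le Cd.\tag{7.3}$$

### Step 2: the boundary transform is Diophantine

By (7.2) with $l=1$, we have $|u_4|\ge\frac12$ in a layer of width $cm^{-r_1}$. So (7.3) gives $d\ge c'm^{-r_1}$ for every admissible $d$. It follows that
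$$|\iota(0)+n/m|\ge\min(1/m,\ c'm^{-r_1})$$
for all large $m$ and all $n$. Thus $\iota(0)$ satisfies (1.1) for some $\gamma$ and $\tau$.

### Step 3: the boundary shear vanishes

Assume $\iota'(0)\ne0$. We show that a smooth solution cannot have the boundary layer required by (7.3).

Continued-fraction convergents approach $\iota(0)$ from both sides. So there are pairs $k_*=(m,n)$, with $m\to\infty$, such that $|\Delta(0)|\le m^{-2}$ and $\Delta$ has a simple zero $\psi_0\in(0,Cm^{-2})$. Put
$$d=m^{-2},\qquad h=m^{-3/2},\qquad I=[0,h],\qquad\rho=m^{1/(8\tau)}.$$
For an integer $l$ to be chosen, take the solution (7.2), and let $R=8\tau r_l$. Using Fourier coefficients in the two angles, define
$$\|y\|_*^2=\sum_{k\in\mathbb Z^2}\big(1+|k-k_*|/\rho\big)^{-2R}\,\|y_k\|_{L^2(I)}^2.$$
Multiplication by a fixed smooth function $c$ has norm at most $\sum_q(1+|q|/\rho)^R\sup_\psi|c_q|$. As $m\to\infty$, this tends to a limit independent of $R$. Set
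$$\Sigma=\sum_{l'<l}h^{l'-l}\|\partial^{l'}y\|_*.$$
For large $m$ we therefore have
$$\|\partial^l(u,v)\|_*\le C\|\partial^ly\|_*+C_l\Sigma,$$
with $C$ independent of $l$. We estimate $\|\partial^ly\|_*$ in three frequency ranges.

*Far modes: $|k-k_*|>\rho^2$.* By (7.2), these contribute at most $C_l\rho^{-R}m^{r_l}=C_l$.

*Near modes: $0<|k-k_*|\le\rho^2$.* On $I$, the symbol of $D$ has modulus at least
$$c\rho^{-2\tau}-Cmh\ge c'm^{-1/4}.$$
Differentiate the first and third equations of (7.1) in $\psi$, insert the other two, and divide by this symbol. This expresses $\partial y_k$ as a matrix times $(u,v)_k$. The matrix is $O(m^{5/4})$, and each $\psi$-derivative of it costs a further factor $O(m^{5/4})$. Since $m^{5/4}\le h^{-1}$, these modes contribute at most $C_l\Sigma$.

*The resonant mode: $k=k_*$.* The components $u_1$ and $v_3$ contribute at most $C_l\Sigma$, directly from (7.1). The other two satisfy
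$$\partial(\Delta u_4)=\Delta u_3-u_2,\qquad\partial(\Delta v_2)=-v_4+im\Delta v_1+\iota'v_2.$$
The coefficients on the right are uniformly bounded on $I$. Their derivatives of order $l'$ are $O(h^{-l'})$.

If $f$ is smooth and $\partial(\Delta f)=g$, then
$$f(\psi)=\frac{\psi-\psi_0}{\Delta(\psi)}\int_0^1g\big(\psi_0+t(\psi-\psi_0)\big)\,dt.$$
The prefactor and its derivatives are uniformly bounded. By Minkowski's inequality, the $l$-th derivative of the integral has $L^2(I)$ norm at most $(l+\frac12)^{-1}\|\partial^lg\|_{L^2(I)}$. So these two components contribute at most $(C/l)\|\partial^ly\|_*+C_l\Sigma$.

Adding the three ranges gives
$$\|\partial^ly\|_*\le\frac Cl\|\partial^ly\|_*+C_l\Sigma+C_l.$$
Fix $l>2C$, and absorb the first term. Interpolation on an interval of length $h$ then gives
$$\sum_{l'\le l}h^{l'}\|\partial^{l'}y\|_*\le C_l(\|y\|_*+h^l).$$
The trace inequality and (7.3) now yield
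$$1=|(u_4)_{k_*}(0)|^2\le Ch^{-1}\big(\|y\|_*^2+h^2\|\partial y\|_*^2\big)\le C_l\,\frac{d+h^{2l}}h\longrightarrow0.$$
This contradiction shows that $\iota'(0)=0$, and completes the proof of Theorem C. ∎

### An example

In cylindrical coordinates $(R,\varphi,Z)$ put $x=(R^2-1)/2$. Consider the Solov'ev equilibrium [So]
$$\Psi=\tfrac32x^2+\tfrac12R^2Z^2,\qquad B=\nabla\Psi\times\nabla\varphi+5\nabla\varphi,\qquad p=-4\Psi,$$
on $\Omega=\{\Psi\le\Psi_b\}$, with $\Psi_b$ small. Lemma 7.1 applies on all of $\Omega$, with
$$\lambda_0=-\tfrac45,\qquad\sigma^\flat=\tfrac15d\varphi+\tfrac23\big(R^{-2}dZ+R^{-4}Z\,dx\big),\qquad w=\tfrac12R^{-4}.$$
On the axis, $|\sigma|^2=\frac1{25}+\frac49<\frac12=w$. So the terms without $\lambda_0$ form a positive definite quadratic form in $(\delta B,\delta p)$ near the axis.

For $\xi$ tangent to $\partial\Omega$, the integral $\int(\xi\times B)\cdot\delta B_\xi$ is the pairing of $\delta B_\xi$ with its Biot–Savart potential. By Schur's test its modulus is at most $C\operatorname{vol}(\Omega)^{1/3}\|\delta B_\xi\|^2$. Hence the equilibrium is stable for small $\Psi_b$.

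Its transform satisfies
$$\frac1{|\iota|}=\frac5{2\pi\sqrt3}\int_0^{2\pi}\Big(1+2\sqrt{2\Psi/3}\,\cos\vartheta\Big)^{-3/2}d\vartheta=\frac5{\sqrt3}\Big(1+\frac52\Psi+O(\Psi^2)\Big).$$
The boundary shear is therefore nonzero. By Theorem C, this tokamak has no smooth linear response to a generic boundary deformation.

## References

[AK] V. I. Arnold, B. A. Khesin, *Topological Methods in Hydrodynamics*, Springer, 1998.

[BFKK] I. B. Bernstein, E. A. Frieman, M. D. Kruskal, R. M. Kulsrud, An energy principle for hydromagnetic stability problems, *Proc. Roy. Soc. A* 244 (1958).

[BL] O. Bruno, P. Laurence, Existence of three-dimensional toroidal MHD equilibria with nonconstant pressure, *Comm. Pure Appl. Math.* 49 (1996).

[C] J. Cantarella, *Topological structure of stable plasma flows*, thesis, University of Pennsylvania, 1999.

[dLS] K. de Lacy, N. Sato, An analytic toroidal MHD equilibrium with trivial Euclidean symmetry group, arXiv:2611.16688.

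[ELP] A. Enciso, A. Luque, D. Peralta-Salas, MHD equilibria with nonconstant pressure in nondegenerate toroidal domains, *J. Eur. Math. Soc.* 27 (2025).

[EP1] A. Enciso, D. Peralta-Salas, Existence of knotted vortex tubes in steady Euler flows, *Acta Math.* 214 (2015).

[EP2] A. Enciso, D. Peralta-Salas, Beltrami fields with a nonconstant proportionality factor are rare, *Arch. Ration. Mech. Anal.* 220 (2016).

[EPP] A. Enciso, J. Peñafiel-Tomás, D. Peralta-Salas, Counterexamples to Grad's conjecture of any knot type, arXiv:2611.21574.

[FF] Exact force-free three-dimensional toroidal equilibria and the sawtooth q(0) problem, arXiv:2611.31603.

[Ge] W. Gerner, Existence and structure of symmetric Beltrami flows on compact 3-manifolds, arXiv preprint, 2020.

[GLT] J. Gómez-Serrano, L. Liehr, M. A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.

[Gr] H. Grad, Toroidal containment of a plasma, *Phys. Fluids* 10 (1967).

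[H] S. Hamada, Hydromagnetic equilibria and their proper coordinates, *Nucl. Fusion* 2 (1962).

[I] O. Issan, L. José, M. Landreman, J. Citrin, B. Tracey, Non-axisymmetric MHD equilibria with an arbitrary number of field periods, arXiv:2611.07672.

[KK] M. D. Kruskal, R. M. Kulsrud, Equilibrium of a magnetically confined plasma in a toroid, *Phys. Fluids* 1 (1958).

[La] M. Landreman, Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces, arXiv:2609.26742.

[Lo] D. Lortz, Über die Existenz toroidaler magnetohydrostatischer Gleichgewichte ohne Rotationstransformation, *Z. Angew. Math. Phys.* 21 (1970).

[Me] C. Mercier, Equilibrium and stability of a toroidal magnetohydrodynamic system in the neighbourhood of a magnetic axis, *Nucl. Fusion* 4 (1964).

[Se] R. T. Seeley, Extension of $C^\infty$ functions defined in a half space, *Proc. Amer. Math. Soc.* 15 (1964).

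[So] L. S. Solov'ev, The theory of hydromagnetic stability of toroidal plasma configurations, *Sov. Phys. JETP* 26 (1968).

[SW] W. Sengupta, H. Weitzner, Low-shear three-dimensional equilibria and vacuum magnetic fields with flux surfaces, arXiv:1809.09225.

[V1] Exact nonsymmetric vacuum magnetic fields with nested toroidal surfaces, arXiv:2610.28466.

[V2] Exact nonsymmetric vacuum magnetic field with nested toroidal flux surfaces and nonzero rotational transform, arXiv:2610.29921.

[Z] E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, *Comm. Pure Appl. Math.* 28 (1975).
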